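\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ave}[1]{\left\langle#1\right\rangle}

\begin{document}

\title{The two-mode quantum Rabi model: Poisson pair correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
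The levels of the quantum Rabi model form a rigid ladder, although the model is regarded as integrable. We show that a second mode restores the two-point statistics predicted by Berry and Tabor: the spectrum of the rotationally symmetric two-mode Rabi Hamiltonian (the linear $E\otimes e$ Jahn--Teller model with a level splitting) has Poisson pair correlation. This holds for all positive values of the coupling and the splitting, with no Diophantine condition and no averaging over parameters. The proof combines adiabatic and Landau--Zener asymptotics for an exact eigenvalue equation with a lattice point count.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Berry--Tabor conjecture \cite{BT} for Hamiltonians of Rabi type. The conjecture predicts that the eigenvalues of a generic integrable system look, on the scale of their mean spacing, like independent random points.

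The quantum Rabi model (QRM) is integrable in the sense of Braak \cite{Braak}, but its levels are very regular. Braak conjectured strict rules for the number of levels in a unit interval. Rudnick \cite{Rudnick} proved them for almost all intervals, using the asymptotics of \cite{BZ}. The rules can fail for large parameters \cite{Lanuza}, but Batchelor and Li \cite{BL} proved them above an explicit energy. In each parity class the counting function stays a bounded distance from a linear function, and the spacings tend to $1$; see also \cite{BNRW}. We ask whether Poisson statistics appear when the two-level system is coupled to two modes.

We take the rotationally symmetric coupling
\[
H=\ba_1^\dagger\ba_1+\ba_2^\dagger\ba_2+\Delta\sigma_z
+g\sigma_x(\ba_1+\ba_1^\dagger)+g\sigma_y(\ba_2+\ba_2^\dagger)
\]
on $L^2(\R^2)\otimes\mathbb C^2$. Here $\ba_1,\ba_2$ are the annihilation operators of the modes, $\sigma_x,\sigma_y,\sigma_z$ are the Pauli matrices, and $g>0$. For $\Delta=0$ this is the linear $E\otimes e$ Jahn--Teller Hamiltonian of molecular physics \cite{LOPS}. After a Fourier transform, $H$ describes an electron in a parabolic quantum dot with Rashba coupling and a Zeeman term.

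Put $\bb_\pm=(\ba_1\mp i\ba_2)/\sqrt2$ and $\sigma_\pm=\frac12(\sigma_x\pm i\sigma_y)$. The coupling is $\sqrt2 g\,\sigma_+(\bb_++\bb_-^\dagger)$ plus its adjoint. Hence $H$ commutes with the angular momentum $\bb_+^\dagger\bb_+-\bb_-^\dagger\bb_-+\frac12\sigma_z$, whose eigenvalues are $\pm j$ with $j=\frac12,\frac32,\dots$. In the occupation number basis, $H$ acts on the eigenspace $\pm j$ by the Jacobi matrix with diagonal entries $d_\pm(k)$, $k\ge0$, and off-diagonal entries $g\sqrt{[k]}$, $k\ge1$, where
\begin{equation}\label{jacobi}
d_\pm(k)=k+j-\tfrac12\pm(-1)^k\Delta,\qquad
[k]=\begin{cases}k,&k\text{ even},\\ k+2j,&k\text{ odd}.\end{cases}
\end{equation}
Setting $j=0$ gives the two parity blocks of the QRM, shifted by $-\frac12$.

The sign of the angular momentum divides the spectrum into two \emph{classes} $\{E_n^+\}$ and $\{E_n^-\}$, which coincide when $\Delta=0$. Let $E_1\le E_2\le\cdots$ be the full spectrum. Weyl's law reads $E_n^2\sim n$ and $\frac12(E_n^\pm)^2\sim n$, so the prediction of Berry and Tabor takes the following form.

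\begin{conj}[Berry--Tabor conjecture for $H$]\label{conj}
For generic $g,\Delta$, the local statistics of $\{E_n^2\}$ are those of a Poisson process of intensity one.
\end{conj}

See \cite{YNTN} for numerical evidence in the Jahn--Teller case. We prove the conjecture for the pair correlation, with no genericity assumption.

\begin{thm}\label{main}
Let $g>0$ and $\Delta>0$ be arbitrary. For every $s>0$,
\[
\lim_{K\to\infty}\frac1K\#\left\{m,n\le K:\ m\neq n,\ |E_m^2-E_n^2|\le s\right\}=2s .
\]
The same holds for each of the sequences $\frac12(E_n^\pm)^2$, and for these $\Delta=0$ is also allowed.
\end{thm}

One application is to the question behind Braak's conjecture: how many levels fall into an interval whose length is comparable to the mean spacing?

\begin{cor}\label{cor}
Let $g,\Delta>0$ and $\mathcal N(t)=\#\{n:E_n^2\le t\}$. For every $s>0$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\big(\mathcal N(t+s)-\mathcal N(t)-s\big)^2dt=s .
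\]
Moreover, all but $o(K)$ of the first $K$ eigenvalues are simple.
\end{cor}

For the QRM the corresponding variance is bounded in $s$. The spacing distribution and the higher correlations in Conjecture~\ref{conj} remain open.

Poisson pair correlation was proved by Sarnak \cite{Sarnak} for almost all flat $2$-tori. Under Diophantine conditions it is known for flat $2$-tori (Eskin, Margulis and Mozes \cite{EMM}), tori with magnetic flux (Marklof \cite{Marklof}), three-dimensional boxes (Kim, Marklof and Welsh \cite{KMW}) and the three-particle Sutherland model (Lutsko \cite{Lutsko}). In all these cases the eigenvalues are the values of an explicit quadratic polynomial. No closed formula is available for the eigenvalues of $H$.

Near energy $N$ the mean spacing is of order $1/N$. In Section~\ref{sec:eq} we derive an exact eigenvalue equation, and in Section~\ref{sec:good} we solve it to within $O(N^{-4})$ for $j\ge N^{3/4}\log N$. The resulting lattice point problem is treated in Section~\ref{sec:count}. Poisson summation leaves an error of the same order as the main term, and van der Corput's method gives cancellation in the dual sum. This strategy is classical for lattice points, and was applied to the pair correlation of $\alpha n^\theta \bmod 1$ in \cite{LST,RS}. The remaining $j$ behave like the QRM. They are too numerous to discard trivially, and we bound their contribution in Section~\ref{sec:bad}.

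Implied constants may depend on $g,\Delta,s$, and $e(t)=e^{2\pi it}$. We write formulas for the class $+$ and allow any real $\Delta$. The other class is obtained by changing the sign of $\Delta$.

\section{The eigenvalue equation}\label{sec:eq}

We use the Bargmann representation, which is a standard tool for both models \cite{RNA,AVSC}. Call $x=E+g^2$ the \emph{shifted} energy, and set
\[
\lambda=E+\tfrac12,\qquad m=j+\Delta,\qquad A=\lambda+m,\qquad B=\lambda-m .
\]
Write the entries of an eigenvector of \eqref{jacobi} as $c_k\sqrt{[1]\cdots[k]}$. Then
\begin{equation}\label{rec}
(d_+(k)-E)c_k+gc_{k-1}+g[k+1]c_{k+1}=0 .
\end{equation}
Use \eqref{jacobi} for all $k\in\Z$. As $[0]=0$, equation \eqref{rec} holds for all $k$ if we put $c_k=0$ for $k<0$. For a Laurent series $\phi=\sum c_kz^k$ with even and odd parts $\phi_e,\phi_o$, the recurrence is equivalent to
\begin{align*}
(z\partial_z+j+\Delta-\lambda)\phi_e+g(z+\partial_z+2j/z)\phi_o&=0,\\
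(z\partial_z+j-\Delta-\lambda)\phi_o+g(z+\partial_z)\phi_e&=0 .
\end{align*}
Substituting $(\phi_e,\phi_o)^T=z^{-j}(z^2-g^2)^{(\lambda+g^2)/2}\,Y$ gives the traceless system
\begin{equation}\label{ode}
z\partial_zY=-\Delta\sigma_zY-\frac{g}{z^2-g^2}
\begin{pmatrix}gm&z(z^2+A)\\ z(z^2+B)&-gm\end{pmatrix}Y .
\end{equation}
The map $\M:Y(z)\mapsto\sigma_zY(e^{i\pi}z)$ acts on its solutions on the universal cover of $|z|>g$, and $\det\M=-1$. Define the entire functions
\[
\D(x,j)=\tfrac i2\tr\M,\qquad F(x,j)=\cos\pi(x-j)-\D(x,j).
\]
They are real for real arguments, since $Y(z)\mapsto\overline{Y(\bar z)}$ then conjugates $\M$ to $\M^{-1}$. A solution $Y$ comes from a Laurent series in $|z|>g$ exactly when it lies in the kernel of $\mathcal T=e^{i\pi(x-j+1/2)}\M-1$. We have
\[
\det\mathcal T=-2ie^{i\pi(x-j+1/2)}F(x,j).
\]

\begin{lem}\label{exact}
There is $C=C(g,\Delta)$ such that the following holds for all $j\ge\frac12$.

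i) Every shifted eigenvalue $x$ of \eqref{jacobi} satisfies $F(x,j)=0$ and $x\ge j-C\sqrt j$.

ii) Every zero of $F(\cdot,j)$ with $\re x\ge j+C\sqrt j$ is a shifted eigenvalue, and is a simple zero.
\end{lem}

\begin{proof}
i) An eigenvector gives an entire $\phi$, so $F=0$. The Jacobi matrix is bounded below by $\inf_k\big(d_+(k)-g\sqrt{[k]}-g\sqrt{[k+1]}\big)\ge j-O(\sqrt j)$.

ii) A zero gives a nonzero solution of \eqref{rec} whose Laurent series converges in $|z|>g$. Let $r=g+\sqrt{2j}$, and choose $k\le-1$ maximizing $|c_k|r^k$ among negative indices. If the maximum is positive, then \eqref{rec} and $[0]=0$ give
\[
\re E-j+|k|-|\Delta|\le gr+\frac{g(|k|+2j)}r\le|k|+g^2+2g\sqrt{2j}.
\]
This is false for large $C$, so $\phi$ is entire. It has exponential type, since the differential equation for $\partial_zY$ has bounded coefficients at infinity. Thus $c_k\sqrt{[1]\cdots[k]}$ decays rapidly and is an eigenvector.

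Eigenvalues of a Jacobi matrix are simple, so $\mathcal T$ has rank one at such a zero $x_0$. Suppose the zero is multiple. Then a column $v(x)$ of the adjugate of $\mathcal T(x)$ satisfies $v(x_0)\ne0$ and $\mathcal Tv=O((x-x_0)^2)$. Differentiating the corresponding solution at $x_0$, we get a Laurent series $\dot\phi$ with $(H-E)\dot\phi=\phi$. Its coefficients satisfy \eqref{rec} for $k\le -1$, so $\dot\phi$ too is entire of exponential type. This contradicts self-adjointness.
\end{proof}

\section{The case of good $j$'s}\label{sec:good}

Let $N$ be large and $j_*=N^{3/4}\log N$. We call $j$ \emph{good} if $j\ge j_*$, and \emph{bad} otherwise. Write $\ave{\cdot}$ for the mean over $t\in[0,2\pi]$, and put
\begin{gather*}
f(\xi)=\ave{\big(1+\sqrt{1-\xi^2}\cos t\big)^{1/2}}={}_2F_1\big(-\tfrac14,\tfrac14;1;1-\xi^2\big),\\
\nu(x,j)=g\sqrt{2x}\,f(j/x).
\end{gather*}
The function $f$ is holomorphic for $\re\xi>0$.

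\begin{lem}\label{f}
On $(0,1]$ the functions $f$, $f'$, $f''$, $-f'''$ and $f-2\xi f'$ are positive. As $\xi\to0$ in $|\arg\xi|\le\pi/4$, we have $f'(\xi)\sim\xi\log(1/\xi)/(\sqrt2\pi)$.
\end{lem}

\begin{proof}
Let $\zeta=1-\xi^2$ and ${}_2F_1(\frac34,\frac54;2;\zeta)=\sum p_n\zeta^n$, so that $p_n>0$. Then
\[
f'=\frac\xi8\sum_{n\ge0} p_n\zeta^n,\qquad f''=\frac18\sum_{n\ge0}\frac{n+1/8}{n+2}\,p_n\zeta^n .
\]
This gives the signs of the three derivatives. The function $f-2\xi f'$ decreases to the value $3/4$ at $\xi=1$. The last claim follows from ${}_2F_1(a,b;a+b;\zeta)\sim-\frac{\Gamma(a+b)}{\Gamma(a)\Gamma(b)}\log(1-\zeta)$ as $\zeta\to1$.
\end{proof}

\begin{prop}\label{wkb}
There are $c,\epsilon_0>0$ and, for large $N$, a real-valued analytic function $S$ on
\[
\Omega=\{N/4\le x\le4N,\quad j_*/4\le j\le(1+\epsilon_0)x\}
\]
with the following properties, uniformly for $(x_0,j_0)\in\Omega$.

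i) $S$ extends holomorphically to $|x-x_0|<cN$, $|j-j_0|<cj_0$, and there $S=\nu+O(N^{3/2}/j_0^2)$.

ii) $\D(x,j_0)=\cos\pi S(x,j_0)+O(N^{-10})$ for complex $x$ with $|x-x_0|\le1$.

iii) For $\xi=j/x$ in a fixed compact subset of $(0,1)$, the functions $S^\pm$ of the two classes satisfy
\[
S^+-S^-=-\frac{\Delta\, h(\xi)}{g\sqrt{2x}}+O\Big(\frac1N\Big),\qquad
h(\xi)=\xi\ave{\big(1+\sqrt{1-\xi^2}\cos t\big)^{-3/2}}.
\]
\end{prop}

We use adiabatic iteration, in the manner of \cite{Berry,Nenciu}. Consider a system
\begin{equation}\label{ad}
\dot Z=-\tfrac i2(\omega\sigma_z+V)Z
\end{equation}
with $V$ off-diagonal. Squares of off-diagonal matrices are treated as scalars. Put $W=-\sigma_zV/(2\omega)$, so that $[\omega\sigma_z,W]=-V$. The substitution $Z=(1-W^2)^{-1/2}(1+W)\tilde Z$ has determinant one. It gives a system of the same form, in which $\omega\sigma_z+V$ is replaced by the traceless part of
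\begin{equation}\label{step}
\omega\sigma_z+\frac{VW+2iW\dot W}{1-W^2}-\frac{WVW+2i\dot W}{1-W^2}.
\end{equation}
The middle term is diagonal and the last is off-diagonal. Let $(\omega_r,V_r)$ be the result of $r$ such steps.

\begin{lem}\label{iter}
Let $0<\eta,\varrho\le1$ and $\ell(t)=\eta+|\cos(\frac12\re t)|$. Suppose $\omega,V$ are holomorphic and $2\pi$-periodic in $|\im t|<\varrho\eta$, with
\[
|\omega|\ge\delta\ell/\eta^2,\qquad\|V\|\le K/\ell,
\]
where $\delta$ is large in terms of $K,\varrho$. Then for $|\im t|<\varrho\eta/4$ and $1\le r\le c_1\varrho\delta$,
\[
\|V_r\|\ll\frac{e^{-r}}\ell,\qquad
|\omega_{r+1}-\omega_r|\ll\frac{e^{-r}\eta^2}{\delta^2\ell^3},\qquad
\Big|\omega_1-\omega-\frac{V^2}{2\omega}\Big|\ll\frac{\eta^2}{\delta^2\ell^3}.
\]
Here $c_1>0$ is absolute, and the implied constants depend on $K,\varrho$.
\end{lem}

\begin{proof}
Suppose that before some step $|\omega|\ge\delta\ell/(2\eta^2)$ and $\|V\|\le\varepsilon/\ell$, with $\varepsilon\le K$. Then $\|W\|\le\varepsilon\eta^2/(\delta\ell^2)$. After narrowing the strip by $d\eta$, with $d\le 1$, Cauchy's estimate gives $\|\dot W\|\le4\varepsilon/(d\delta\ell)$. Put $q=K^2\delta^{-2}+(d\delta)^{-1}$. By \eqref{step} the new $V$ is $O(q\varepsilon/\ell)$, and $\omega$ changes by
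\[
\frac{V^2}{2\omega}+O\Big(\frac{q\varepsilon^2\eta^2}{\delta\ell^3}\Big),
\]
with absolute constants. In the first step take $d=\varrho/2$, which reduces $\varepsilon$ to $O(1/\delta)$. In later steps take $d=C_1/\delta$, with $C_1$ a large absolute constant, so that each step divides $\varepsilon$ by at least $e$. There is room for $\lfloor\varrho\delta/(4C_1)\rfloor$ such steps. The total change in $\omega$ is $O(\eta^2/(\delta\ell^3))$, so the lower bound on $|\omega|$ persists.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wkb}]
Let $w=z^2=\rho e^{it}$, where $|B|<|\rho|<|A|$, and put
\[
Q=\frac{(w+A)(w+B)}w,\qquad\gamma=\Big(\frac{w+A}{w+B}\Big)^{1/4},\qquad
G=\begin{pmatrix}\gamma&\gamma\\ \gamma^{-1}&-\gamma^{-1}\end{pmatrix}.
\]
For a suitable branch of $\gamma$, the substitution $Y=GZ$ turns \eqref{ode} into \eqref{ad}, with
\[
\omega=g\sqrt Q\,\frac w{w-g^2},\qquad V=\Big(\Delta+\frac{g^2m}{w-g^2}-\frac mQ\Big)\sigma_x .
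\]
When $t$ increases by $2\pi$, $G$ becomes $-i\sigma_zG$. Hence $\D$ is half the trace of the monodromy of this periodic system.

Let $\epsilon$ be a small absolute constant, $\epsilon_0=\epsilon^2/3$, and let $c$ be small in terms of $\epsilon$. Write $\xi_0$ for the value of $m/\lambda$ at $(x_0,j_0)$. We apply Lemma~\ref{iter} on the polydisc in i), distinguishing two cases.

\emph{Case 1: $1-\xi_0^2\ge\epsilon^2$.} Take $\rho=\sqrt{AB}$, $\eta=\xi_0$ and $\varrho=c$. Then
\[
Q=2\lambda\big(1+\sqrt{1-m^2/\lambda^2}\cos t\big).
\]
At $(x_0,j_0)$ and for real $t$ this is positive and $\asymp N\ell^2$. On the polydisc and the strip it changes by a factor $1+O_\epsilon(c)$. So $|\omega|\asymp\sqrt N\ell$ and $\|V\|\ll1/\ell$, and the lemma applies with $\delta\asymp\sqrt N\eta^2$. For the arguments in ii) and real $t$ we have $\im\omega\ll N^{-1/2}$.

\emph{Case 2: $|1-\xi_0^2|<\epsilon^2$.} Take $\rho=\epsilon\lambda$ and $\eta=\varrho=1$. Now $Q=2\lambda(1+O(\epsilon))$ and $\|V\|\ll_\epsilon1$, so the lemma applies with $\delta=\frac12g\sqrt{x_0}$. For the arguments in ii) we have $\int_0^{2\pi}|\im\omega|\,dt\le C_2\epsilon\delta$ with $C_2$ absolute. We fix $\epsilon\le c_1/C_2$.

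In both cases $\delta\asymp j_0^2N^{-3/2}\gg(\log N)^2$. Define
\[
S=\ave{\omega_{r_0}},\qquad r_0=\lceil10\log N\rceil .
\]
Since $i\partial_t=-w\partial_w$, each $\omega_r$ is a rational function of $w,\sqrt Q$ and the parameters, with real coefficients. So $S$ is real for real parameters. Near the boundary between the cases, both circles lie in the annulus on which Case 2 shows $\omega_{r_0}$ to be holomorphic. The two definitions therefore agree there.

As $\ave{\eta^2\ell^{-3}}\ll1$, the lemma gives
\begin{equation}\label{Sexp}
S=\ave{\omega}+\ave{V^2/(2\omega)}+O(\delta^{-2})=\ave\omega+O(1/\delta).
\end{equation}
Also $g\ave{\sqrt Q}=\nu(\lambda,m)$, so $\ave\omega=\nu(x,j)+O(N^{-1/2})$. This proves i).

For ii), perform $r=\lfloor c_1\varrho\delta\rfloor$ steps. The substitutions are periodic, so they preserve the trace of the monodromy. Gronwall's inequality gives
\[
\D-\cos\pi\ave{\omega_r}\ll\exp\Big(\frac12\int_0^{2\pi}|\im\omega_r|\,dt\Big)\int_0^{2\pi}\|V_r\|\,dt\ll N^{-10}
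\]
in both cases. Since $\ave{\omega_r}=S+O(e^{-r_0})$ and $\im S\ll1$, we obtain ii).

In iii) we have $\delta\asymp\sqrt N$, and \eqref{Sexp} becomes
\[
S=g\ave{\sqrt Q}+g^3\ave{\frac{\sqrt Q}w}
+\frac1{2g}\ave{\frac{(\Delta+g^2m/w-m/Q)^2}{\sqrt Q}}+O\Big(\frac1N\Big).
\]
We extract the part which is odd in $\Delta$, using $m=j+\Delta$ and $\partial_mQ=-2m/w$. Up to $O(1/N)$, the first term contributes $-\Delta gj\ave{w^{-1}Q^{-1/2}}$, the second contributes nothing, and the third contributes $\Delta gj\ave{w^{-1}Q^{-1/2}}-\Delta g^{-1}j\ave{Q^{-3/2}}$. Evaluating the last mean on $|w|=\sqrt{AB}$ gives iii).
\end{proof}

By i), $S\ll\sqrt N$ and $\partial_xS\ll N^{-1/2}$. So for $\kappa=\pm1$ the equation
\begin{equation}\label{model}
x=k+\kappa S(x,j)
\end{equation}
has a unique solution $x_\kappa(k,j)=k+O(\sqrt N)$, holomorphic on slightly smaller polydiscs. We call the numbers $x_\kappa(k,j)$ with $k\in j+2\Z$ the \emph{model points}.

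\begin{cor}\label{match}
Let $j$ be good. The shifted eigenvalues of \eqref{jacobi} in $[N/2,3N]$ can be matched with distinct model points at distance $O(N^{-4})$. Every model point $x\in[N/2+1,3N-1]$ with $x\ge j+N^{2/3}$ is matched.
\end{cor}

\begin{proof}
By Proposition~\ref{wkb},
\[
F=-2\sin\tfrac\pi2(x-j-S)\,\sin\tfrac\pi2(x-j+S)+O(N^{-10}).
\]
Outside the discs of radius $N^{-4}$ about the model points, the product is $\gg N^{-8}$. Each component of the union of these discs contains at most two model points. Now apply Rouch\'e's theorem and Lemma~\ref{exact}.
\end{proof}

\section{Counting close pairs}\label{sec:count}

Call a real analytic function $\Theta$ of three variables \emph{admissible} on a set if it is homogeneous of degree $\frac12$ near that set, and $\Theta$, $\partial_1\Theta$ and the Hessian $\det\Theta''$ do not vanish on it.

\begin{prop}\label{lattice}
Let $\Theta$ be admissible on a compact set $\K$, and let $\Theta_N$ be real functions converging to $\Theta$ in $C^\infty$ near $\K$. Let $N_1=N$, $1\le N_2,N_3\ll N$ and $N^{1/100}\le U\ll\sqrt N$. For a translate $\Gamma$ of $2\Z^3$ and $\beta\in\R$, let $\mathcal R$ be the number of $n\in\Gamma$ such that
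\[
u=(n_1/N_1,n_2/N_2,n_3/N_3)\in\K,\qquad\dist\big(U\Theta_N(u),\beta+2\Z\big)\le s/N .
\]

i) We have $\mathcal R\ll N_2N_3+NU^2$.

ii) If $N_2=N_3=N$, $U=\sqrt N$ and $\K$ is Jordan measurable, then $\mathcal R=(\frac s8\vol\K+o(1))N^2$.
\end{prop}

\begin{proof}
Let $\psi\ge0$ be smooth and supported in a small neighbourhood of $\K$, and let $\widehat\varphi\in C_c^\infty(\R)$. By Poisson summation,
\begin{multline}\label{smooth}
\sum_{n\in\Gamma}\psi(u)\sum_{l\in\beta+2\Z}\varphi\big(N(U\Theta_N(u)-l)\big)\\
=\frac1{2N}\sum_{t\in\Z}\widehat\varphi\Big(\frac t{2N}\Big)\sum_{n\in\Gamma}\psi(u)\,e\Big(\frac t2\big(U\Theta_N(u)-\beta\big)\Big).
\end{multline}
For i) it suffices to bound \eqref{smooth}, taking nonnegative majorants for $\psi$ and $\varphi$. For ii) it suffices to show that \eqref{smooth} equals $(\frac1{16}\int\psi\int\varphi+o(1))N^2$. Indeed, applying this to $\varphi(v)e(\tau v)$ with $\varphi\ge0$, L\'evy's continuity theorem allows us to replace $\varphi$ by the indicator of $[-s,s]$. We then approximate the indicator of $\K$ from above and below.

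The term $t=0$ is $O(N_2N_3)$, and gives the main term in ii). Split the other terms smoothly into ranges $|t|\asymp N_4=2^{-r}N$, where $1\ll N_4\ll N$. Put
\[
u_4=t/N_4,\qquad T=N_4U,\qquad\Psi_N=\tfrac12u_4\Theta_N,\qquad\Psi=\tfrac12u_4\Theta .
\]
Euler's relations $u\cdot\nabla\Theta=\frac12\Theta$ and $\Theta''u=-\frac12\nabla\Theta$ show that the Hessian of $u_4\Theta$ is $u_4^2\,\Theta\det\Theta''\ne0$. After a partition of unity we may assume that $\nabla\Psi$ and $\nabla\Psi_N$ are diffeomorphisms on a fixed ball containing the support of the weight in its interior.

Let $\Sigma$ be one of the resulting sums over $(n,t)$, without the factor $1/(2N)$. Poisson summation in all four variables gives
\[
\Sigma=\frac{N_1N_2N_3N_4}8\sum_he(h\cdot n_0)\int\psi_N(u)\,e\Big(T\Psi_N(u)-\sum_{i=1}^4N_ih_iu_i\Big)du .
\]
Here $h\in(\frac12\Z)^3\times(\frac\beta2+\Z)$, $n_0\in\Gamma\times\{0\}$, and the weights $\psi_N$ are bounded in $C^\infty$. We have $T\gg N^{1/100}$ and $\partial_1\Psi\ne0$. So integration by parts makes all terms negligible, except those with $N|h_1|\asymp T$ and $N_i|h_i|\ll T$ for all $i$. Such terms have $h_1\neq0$, so they exist only if $T\gg N$. There are then $O(T^4/(N_1N_2N_3N_4))$ of them, and each integral is $O(T^{-2})$ by stationary phase. Hence
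\begin{equation}\label{T2}
\Sigma\ll T^2=N_4^2U^2 .
\end{equation}
Summing over $N_4$ proves i).

In ii), the bound \eqref{T2} reads $\Sigma\ll4^{-r}N^3$. It is thus enough to prove $\Sigma=o(N^3)$ for each fixed $r$. The points $p=(N_ih_i/T)_i$ run over a translate of $N^{-1/2}\Gamma_r$, for a fixed lattice $\Gamma_r$. Define $\Psi_N^*(p)=\Psi_N(u)-p\cdot u$, where $\nabla\Psi_N(u)=p$, and define $\Psi^*$ likewise. Then $\Psi_N^*\to\Psi^*$ in $C^\infty$. Stationary phase with error $O(T^{-3})$ \cite[\S7.7]{Hormander} gives
\begin{equation}\label{dual}
\Sigma\ll N\Big|\sum_p\psi_N^*(p)\,e\big(T\Psi_N^*(p)+h\cdot n_0\big)\Big|+N^{3/2},
\end{equation}
where the $\psi_N^*$ are bounded in $C^1$ and supported in a fixed compact set.

The function $\Psi^*$ is not a polynomial. To see this, note that $\partial_i\Psi^*=-u_i$. Changing $u_4$ alone rescales $(p_1,p_2,p_3)$ and fixes $p_4$. So $u_1,u_2,u_3$ are homogeneous of degree zero in $(p_1,p_2,p_3)$. If they were polynomials they would depend on $p_4$ only, which is impossible for a diffeomorphism.

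Consequently there is $v\in\Gamma_r$ with $\partial_v^4\Psi^*\not\equiv0$. By analyticity, all but an arbitrarily small volume of the support is covered by finitely many cubes on which $|\partial_v^4\Psi^*|\asymp1$. In each cube we sum along progressions with step $N^{-1/2}v$. These have length $O(M)$, where $M=\sqrt N$, and along them the phase has fourth derivative $\asymp T/N^2\asymp1/M$.

Van der Corput's test \cite[Theorem 5.13]{Titchmarsh} bounds an exponential sum of length at most $M$, whose phase has fourth derivative $\asymp\mu$, by $O(M\mu^{1/14}+M^{3/4}\mu^{-1/14})$. Here this is $O(M^{13/14})$. By partial summation the sum in \eqref{dual} is $o(N^2)$, as required.
\end{proof}

The next lemma verifies admissibility for our phases. Subscripts on $\nu$ denote derivatives.

\begin{lem}\label{adm}
i) For $0<j,j'\le k$, the function $\nu(k,j)+\nu(k,j')$ is admissible, and so is $\nu(k,j)-\nu(k,j')$ where $j\ne j'$.

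ii) For $\theta\ge0$, the function
\[
\Theta_\theta(k,j,d)=d\int_0^1\nu_j(k,j+v\theta d)\,dv
\]
is admissible where $d\ne0$ and $j,\,j+\theta d\in(0,k]$. If $f(\xi)$ is replaced by $\xi^2$, it is admissible whenever $d\neq 0$ and $k,\,j,\,j+\theta d>0$.
\end{lem}

\begin{proof}
Drop the factor $g\sqrt2$ and put $\xi=j/k$. Then
\begin{gather*}
\nu_j=\frac{f'}{k^{1/2}},\quad\nu_k=\frac{f-2\xi f'}{2k^{1/2}},\quad
\nu_{jj}=\frac{f''}{k^{3/2}},\quad\nu_{kj}=-\frac{f'+2\xi f''}{2k^{3/2}},\\
\chi:=\nu_{kk}-\frac{\nu_{kj}^2}{\nu_{jj}}=-\frac1{4k^{3/2}}\Big(f+\frac{f'^2}{f''}\Big).
\end{gather*}
Also $(f+f'^2/f'')'=3f'-f'^2f'''/f''^2$. By Lemma~\ref{f}, the functions $\nu,\nu_j,\nu_k,\nu_{jj}$ are positive, and $\nu_{kj},\chi,\partial_j\chi$ are negative. With $\xi^2$ in place of $f$ all these signs persist, except that of $\nu_k$.

The Hessian of $\nu(k,j)\pm\nu(k,j')$ is
\[
\pm\nu_{jj}(k,j)\,\nu_{jj}(k,j')\big(\chi(k,j)\pm\chi(k,j')\big),
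\]
and i) follows. In ii), $\Theta_\theta$ and $\partial_k\Theta_\theta$ are nonzero by the signs of $\nu_j$ and $\nu_{kj}$. For $\theta>0$ we have $\Theta_\theta=(\nu(k,j')-\nu(k,j))/\theta$ with $j'=j+\theta d$. Its Hessian is therefore
\[
-d\,\nu_{jj}(k,j)\,\nu_{jj}(k,j')\int_0^1\partial_j\chi(k,j+v\theta d)\,dv\ne0 .
\]
By continuity this formula also holds for $\theta=0$.
\end{proof}

Fix two classes, with functions $S,S'$, and two signs $\kappa,\kappa'$. Call the model points $x=x_\kappa(k,j)$ and $x'=x_{\kappa'}(k',j')$ of these classes \emph{close} if $|x-x'|\le s/N$. Put
\[
\Xi(k,j,j')=\kappa S(x,j)-\kappa'S'(x,j'),\qquad x=x_\kappa(k,j).
\]
By \eqref{model},
\begin{equation}\label{diff}
(x-x')\big(1+O(N^{-1/2})\big)=\Xi(k,j,j')-(k'-k),
\end{equation}
and $k'-k$ runs over $j'-j+2\Z$.

\begin{prop}\label{bulk}
Let $\K\subset\{\frac12\le u_1\le3,\ 0<u_2,u_3<u_1\}$ be compact and Jordan measurable. If $\kappa=\kappa'$, assume that $u_2\ne u_3$ on $\K$. Then the number of close pairs with $(k,j,j')\in N\K$ is $(\frac s2\vol\K+o(1))N^2$.
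\end{prop}

\begin{proof}
By Proposition~\ref{wkb} i) and Cauchy's estimates, $N^{-1/2}\Xi(Nu)$ converges in $C^\infty$ to $\kappa\nu(u_1,u_2)-\kappa'\nu(u_1,u_3)$, which is admissible. The triples $(k,j,j')$ form four translates of $2\Z^3$, and $j'-j$ is constant modulo $2$ on each. Apply \eqref{diff} and Proposition~\ref{lattice} ii).
\end{proof}

\begin{prop}\label{near}
Let $\kappa=\kappa'$, $j_*/N\le\eta\le3$ and $0<\theta\le1$. Consider the close pairs with
\[
k\in[N/2,3N],\quad j,j'\in[\eta N,2\eta N],\quad j,j'\le k+N^{2/3},\quad|j-j'|\le\theta\eta N .
\]

i) If the classes are equal, the number of such pairs with $j\ne j'$ is $O(\theta\eta^2N^2+N^{8/5})$, uniformly in $\eta$ and $\theta$.

ii) If the classes differ, $\Delta\ne0$ and $\eta$ is fixed, the number of such pairs is $O_\eta(\theta N^2)+o(N^2)$.
\end{prop}

\begin{proof}
i) Put $\mu=\eta\log(10/\eta)$ and $d=j'-j$. In the present range, Lemma~\ref{f} gives $\nu_j\asymp\mu N^{-1/2}$ and $-\nu_{kj}\asymp\mu N^{-3/2}$. By Proposition~\ref{wkb} i), on the polydiscs,
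\[
\partial_jS-\nu_j\ll\eta^{-3}N^{-3/2}=o(\mu N^{-1/2}).
\]
Therefore
\begin{equation}\label{Xi}
\Xi=-\kappa d\Big(\int_0^1\nu_j(k,j+vd)\,dv+o(\mu N^{-1/2})\Big).
\end{equation}
The bound for the error persists under differentiation in the variables $k/N$, $j/(\eta N)$, $j'/(\eta N)$. Split into dyadic ranges $D\le|d|<2D$, and put $U=D\mu/\sqrt N$. Then $|\Xi|\asymp U$ and $|\partial_k\Xi|\asymp U/N$.

The ranges with $U<N^{1/100}$ contain $O(N^{151/100})$ pairs $(j,j')$ in total. Fix one of these. Since $|\Xi|\gg N^{-3/4}$, a close pair has $k'\ne k$ in \eqref{diff}, and so $U\gg1$. Thus $\Xi$ is monotone in $k$, with $|\partial_k\Xi|\gg1/N$. Each of the $O(N^{1/100})$ possible integers $k'-k$ therefore occurs for $O(1)$ values of $k$. These ranges contribute $O(N^{8/5})$.

For $U\ge N^{1/100}$ we apply Proposition~\ref{lattice} i) to $\Theta_N=\Xi/U$, in the variables $(k,j,d)$, with $N_2=\eta N$ and $N_3=D$. It gives the bound
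\begin{equation}\label{block}
O(\eta ND+D^2\mu^2)=O(\eta ND).
\end{equation}
To see that this is uniform in $\eta$ and $D$, it suffices to prove it along any sequence with $N\to\infty$, $\eta\to\eta_0$ and $D/(\eta N)\to\theta_0$. By \eqref{Xi}, $\Theta_N$ then converges in $C^\infty$ to a nonzero multiple of $\Theta_{\theta_0}$, up to a rescaling of the variables. If $\eta_0=0$, then $f$ is replaced by $\xi^2$, by the last claim of Lemma~\ref{f}. In either case Lemma~\ref{adm} ii) shows that the limit is admissible on the limiting range of the variables, hence on a compact neighbourhood $\K$ of it. This justifies \eqref{block}. Summing over $D\le\theta\eta N$ proves i).

ii) Now $\Xi$ contains the additional term $\kappa(S-S')(x,j')$, which is $O(N^{-1/2})$ on the polydiscs. The preceding argument is unaffected once $|d|$ exceeds a large constant. For each remaining value of $d$, including $d=0$, we have $\Xi\ll N^{-1/2}$. A close pair must then have $k'=k$ and $\Xi\ll1/N$. By Proposition~\ref{wkb} iii), this forces
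\[
2g^2d\,f'(\xi)\pm\Delta\, h(\xi)\ll N^{-1/2}
\]
for $\xi=j/x$ in any fixed compact subset of $(0,1)$. The left side is analytic on $(0,1)$. It is not identically zero, because $h(\xi)\asymp1/\xi$ and $f'(\xi)\to0$ as $\xi\to0$. So only $o(N^2)$ pairs $(k,j)$ qualify.
\end{proof}

\section{Bounding the exceptional set}\label{sec:bad}

For bad $j$ the adiabatic approximation is no longer accurate enough. We replace it by the statement that $\D$ cannot be too flat as a function of $j$.

\begin{prop}\label{LZ}
For large $N$, $N/2\le x\le3N$, $0\le j\le j_*$ and fixed integers $a,b\ge0$,
\[
\partial_x^a\partial_j^b\D\ll N^{-a/2-3b/4}(\log N)^{3b}.
\]
Moreover, $\max_{1\le b\le3}N^{3b/4}|\partial_j^b\D|\gg1$.
\end{prop}

\begin{proof}
Put
\[
\LL=\log N,\qquad L=2g^{1/2}\lambda^{1/4},\qquad y=(g/2)^{1/2}j\lambda^{-3/4}.
\]
Let $x$ be real, and allow complex $y$ with $|y|\ll\LL$ and $|\im y|\le\LL^{-3}$.

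\emph{Step 1: reduction to a driven two-level system.}
Follow \eqref{ode} along $z=(AB)^{1/4}e^{i\tau}$, $0\le\tau\le\pi$. A constant diagonal conjugation turns the leading off-diagonal entries $g(z+A/z)$ and $g(z+B/z)$ into
\[
g(\sqrt A+\sqrt B)\cos\tau\mp ig(\sqrt A-\sqrt B)\sin\tau .
\]
Expand the square roots and conjugate by $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. We obtain
\begin{equation}\label{driven}
i\partial_\tau Y=\Big(\frac{L^2-y^2}2\cos\tau\,\sigma_z-\frac{Ly}{\sqrt2}\sin\tau\,\sigma_y+\Delta\sigma_x+O(N^{-1/5})\Big)Y .
\end{equation}
If $\mathcal U$ is its propagator from $0$ to $\pi$, then $\D=\frac i2(\mathcal U_{12}+\mathcal U_{21})$.

Omit the error term for now. Substitute $\sin\tau=1-v^2/L^2$, where $v$ increases from $-L$ to $L$, and $Y=\exp\big(\frac i2(1-y^2/L^2)v^2\sigma_z\big)X$. Then
\begin{equation}\label{X}
X'=VX,\qquad V=b_+e^{-iv^2}\sigma_++b_-e^{iv^2}\sigma_-,
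\end{equation}
where, with $u=v/L$,
\[
b_\pm=\frac{\pm y(1-u^2)-i\sqrt2\Delta/L}{\sqrt{1-u^2/2}}\,e^{\pm iy^2u^2}.
\]
Thus $b_\pm\ll\LL$, $b_\pm'\ll\LL^3/L$ and $b_\pm(0)=\pm y+O(1/L)$. Also
\[
b_+b_-=-y^2q(u)+O(\LL/L),\qquad q(u)=\frac{(1-u^2)^2}{1-u^2/2}.
\]

\emph{Step 2: comparison with the Landau--Zener system.}
For $|v|\ge\LL^3$ put $W=\frac i{2v}\sigma_zV$ and $X=(1+W)\tilde X$. Since $W'=V+O(\LL^3/v^2)$ and $VW=-\frac i{2v}b_+b_-\sigma_z$, we get
\begin{equation}\label{outer}
\tilde X'=\Big(\frac{iy^2q(v/L)}{2v}\sigma_z+O\Big(\frac{\LL^3}{v^2}\Big)\Big)\tilde X .
\end{equation}
Its propagators on $\LL^3\le\pm v\le L$ are bounded, because $|\im y^2|\log L\ll1$.

The Landau--Zener system is \eqref{X} with $b_\pm=\pm y$. It satisfies \eqref{outer} with $q=1$ for all $|v|\ge\LL^3$. On $|v|\le\LL^3$ its matrix is skew-Hermitian up to $O(\LL^{-3})$, so its propagators are bounded there too. By \eqref{outer}, its solutions have the form $|v|^{iy^2\sigma_z/2}X_\pm+o(1)$ as $v\to\pm\infty$. Here $X_+=\mathcal S(y)X_-$, with $\mathcal S$ bounded and holomorphic in $y$.

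Let $R=L^{1/3}$. On $|v|\le R$ the matrices of the two systems differ by $O(\LL^3R^2/L)$ in $L^1$. On $|v|\ge R$, both $W$ and the integral of the error in \eqref{outer} are $O(\LL^3/R)$. Hence all propagators of \eqref{X} are bounded, and composing the three pieces gives
\begin{equation}\label{U}
\mathcal U=e^{i\vartheta\sigma_z/2}\,\mathcal S(y)\,e^{-i\vartheta\sigma_z/2}+O(N^{-1/13}),\qquad
\vartheta=L^2+y^2(\log L+c_0),
\end{equation}
where $c_0=-1+\int_0^1(q(u)-1)\,du/u$.

By Gronwall's inequality, restoring the error term in \eqref{driven} does not affect \eqref{U}. If we move $x$ by a complex amount at most $\sqrt N$, keeping $j$ and the path fixed, the matrix in \eqref{driven} changes by $O(1)$. So $\D$ remains bounded, and Cauchy's estimates give the first assertion.

\emph{Step 3: the lower bound.}
For real $y$ we have $\mathcal S\in SU(2)$, and the Landau--Zener formula \cite{Zener} reads
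\[
\mathcal S_{12}(y)=\frac{\sqrt\pi\,y\,e^{-i\pi/4}e^{-\pi y^2/4}\,2^{iy^2/2}}{\Gamma(1+iy^2/2)} .
\]
Indeed, the first component satisfies $X_1''+2ivX_1'+y^2X_1=0$. This is solved by the Hermite function $H_{iy^2/2}(e^{-i\pi/4}v)$, whose asymptotics \cite[\S10.6]{Lebedev} give the formula.

By \eqref{U} and Cauchy's estimates, for real $y\ge0$ the function $-\D$ agrees up to $o(1)$, together with its first three $y$-derivatives, with
\[
G_0(y)=\alpha(y)\sin\Phi(y).
\]
Here
\[
\alpha(y)=\sqrt{1-e^{-\pi y^2}},\qquad\Phi(y)=\Phi_0+\Lambda y^2-\arg\Gamma(1+iy^2/2),
\]
with $\Phi_0=L^2-\pi/4$ and $\Lambda=\log L+c_0+\frac12\log 2$. Since $y\ll\LL$, Stirling's formula gives $\Phi'\sim2\Lambda y$ and $\Phi''\sim2\Lambda$. Also $\alpha'/\alpha\ll y^{-1}$ and $\alpha''/\alpha\ll y^{-2}$.

Let $K$ be a large constant. For $y\ge K\Lambda^{-1/2}$,
\[
G_0'=\alpha\Phi'\big(\cos\Phi+O(K^{-2})\big),\qquad
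G_0''=-\alpha\Phi'^2\big(\sin\Phi+O(K^{-2})\big).
\]
As $\Phi'\ge\alpha\Phi'\ge1$, one of these has absolute value $\gg1$.

For $y=\Lambda^{-1/2}v$ with $0\le v\le K$, the function $\Lambda^{1/2}G_0$ differs by $o(1)$ in $C^3[0,K]$ from $\sqrt\pi\,G_1(v)$, where $G_1=v\sin\phi$ and $\phi=\Phi_0+v^2$. Now
\[
G_1'=\sin\phi+2v^2\cos\phi,\qquad G_1''=-4v^3\sin\phi+6v\cos\phi .
\]
These linear forms in $(\sin\phi,\cos\phi)$ have determinant $6v+8v^5$, so they have no common zero for $v>0$. At $v=0$ we have $G_1'=\sin\Phi_0$ and $G_1'''=6\cos\Phi_0$. By compactness, $\max_{1\le b\le3}|G_1^{(b)}|\gg1$ uniformly in $v$ and $\Phi_0$. Returning to $G_0$ and $y$ multiplies the $b$-th derivative by $\Lambda^{(b-1)/2}\ge1$, which completes the proof.
\end{proof}

For a finite family $\A$ of real numbers, put
\[
P(\A)=\sum_{n\in\Z}\#\big(\A\cap[n/N,(n+1)/N)\big)^2 .
\]
Then $\sqrt P$ is subadditive. By Cauchy--Schwarz, the number of pairs in $\A\times\A'$ at distance at most $s/N$ is $O(\sqrt{P(\A)P(\A')})$.

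Let $\A$ now be the family of all shifted eigenvalues in $[N-1,2N+1]$. The \emph{exceptional set} $\A_\theta\subset\A$ consists of those with $j\le\theta N$ or $j\ge x-\theta N$.

\begin{prop}\label{exc}
We have $P(\A)\ll N^2$. For fixed $0<\theta<\frac14$, we have $P(\A_\theta)\le C\theta N^2+o(N^2)$, with $C$ independent of $\theta$.
\end{prop}

\begin{proof}
We first show that the eigenvalues with bad $j$ satisfy
\begin{equation}\label{badP}
P\ll N^{35/18+o(1)}.
\end{equation}
We may fix the class and the residue of $j$ modulo $2$, so that $\cos\pi(x-j)$ does not depend on $j$. By Proposition~\ref{LZ}, $\max(|\partial_xF|,|\partial_x^2F|)\ge1$, and $\partial_x^2F$, $\partial_x^3F$ are bounded. Hence each $j$ has $O(1)$ eigenvalues in any unit interval, and there are $O(N^{7/4+o(1)})$ eigenvalues in all.

For fixed $x_0$, let $G(y)=F(x_0,N^{3/4}y)$ on $0\le y\le\log N$. By Proposition~\ref{LZ}, this range splits into $N^{o(1)}$ intervals, on each of which one of $|G'|,|G''|,|G'''|$ is $\gg1$. Recall the sublevel set estimate: if $|G^{(b)}|\gg1$ on an interval, then the part where $|G|\le\varepsilon$ consists of $O(1)$ intervals of length $O(\varepsilon^{1/b})$.

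An eigenvalue within $1/N$ of $x_0$ has $G(jN^{-3/4})\ll1/N$. The number of such eigenvalues is therefore
\begin{equation}\label{cluster}
\ll N^{3/4-1/3+o(1)}=N^{5/12+o(1)}.
\end{equation}

Call an eigenvalue \emph{flat} if $N^{3/4}|\partial_j\D(x,j)|\le N^{-4/9}$. A flat eigenvalue within distance $1$ of $x_0$ has $|G'|\le2N^{-4/9}$, by the bound on $\partial_x\partial_j\D$. Applying the sublevel set estimate to $G'$, we find $O(N^{3/4-2/9+o(1)})$ flat eigenvalues per unit interval. By \eqref{cluster}, the flat eigenvalues satisfy
\[
P\ll N^{7/4-2/9+5/12+o(1)}=N^{35/18+o(1)}.
\]

A non-flat eigenvalue within $1/N$ of $x_0$ has $|G'|\ge\frac12N^{-4/9}$. This inequality defines $N^{o(1)}$ intervals. On each of them, the condition $G\ll1/N$ allows $O(N^{3/4-1+4/9})=O(N^{7/36})$ values of $j$. So the non-flat eigenvalues satisfy $P\ll N^{7/4+7/36+o(1)}=N^{35/18+o(1)}$. This proves \eqref{badP}.

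For good $j$ we pass to model points by Corollary~\ref{match}. We split them according to the class, the sign $\kappa$, and the dyadic range $j\in[\eta N,2\eta N]$. By Lemma~\ref{exact} they satisfy $j\le k+O(\sqrt N)$. Each block has $O(\eta N^2)$ points, and distinct points of a block with the same $j$ are not close. So Proposition~\ref{near} i) gives $P\ll\eta N^2+N^{8/5}$ for each block. Summing $\sqrt P$ over the blocks proves $P(\A)\ll N^2$, and gives the required bound for $j\le\theta N$.

The points with $j\ge x-\theta N$ number $O(\theta N^2)$ and lie in $O(1)$ blocks with $\eta\asymp1$. Close pairs among them have $|j-j'|\le2\theta N$. Proposition~\ref{near} i) then gives $P\ll\theta N^2+N^{8/5}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\begin{proof}
Fix two classes, assuming $\Delta\ne0$ if they differ, and let $1\le\alpha<\beta\le2$. Let $R$ count the ordered pairs $(x,x')$ of shifted eigenvalues from these classes, with different labels, such that $x\in[\alpha N,\beta N]$ and $|x-x'|\le s/N$. We claim that
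\begin{equation}\label{local}
R\sim2sN^2\int_\alpha^\beta u^2du .
\end{equation}

Let $\theta,\theta'>0$ be small. By Proposition~\ref{exc}, the number of pairs with a member in $\A_{2\theta}$ is $O(\sqrt\theta N^2)+o(N^2)$. By Corollary~\ref{match}, the other pairs give distinct close pairs of model points, with $s+\theta$ in place of $s$. Their triples $(k,j,j')/N$ lie in
\[
\{\alpha-\theta\le u_1\le\beta+\theta,\quad\theta\le u_2,u_3\le u_1-\theta\}.
\]
By Proposition~\ref{near}, those with $\kappa=\kappa'$ and $|u_2-u_3|<\theta'$ number $O_\theta(\theta'N^2)+o(N^2)$. The rest are counted by Proposition~\ref{bulk}, for each of the four choices of $(\kappa,\kappa')$. Letting $N\to\infty$, then $\theta'\to0$, then $\theta\to0$ gives the upper bound in \eqref{local}.

For the lower bound, apply Proposition~\ref{bulk}, with $s-\theta$ in place of $s$, to
\[
\{\alpha+\theta\le u_1\le\beta-\theta,\quad\theta\le u_2,u_3\le u_1-\theta,\quad|u_2-u_3|\ge\theta\}.
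\]
All the model points involved are matched with eigenvalues by Corollary~\ref{match}. This proves \eqref{local}.

The same matching, with $\#\A_\theta\le P(\A_\theta)$, shows that each class has $(\frac32+o(1))N^2$ shifted eigenvalues in $[N,2N]$. This is Weyl's law.

Near $x=uN$, the condition $|E^2-E'^2|\le s$ reads $|x-x'|\le(s+o(1))/(2uN)$. Divide $[1,2]$ into short intervals, apply \eqref{local} to each, and sum over the four pairs of classes. The number of pairs with $x\in[N,2N]$ and $|E^2-E'^2|\le s$ is then asymptotic to
\[
4N^2\int_1^2\frac su\,u^2du=2s\cdot3N^2 .
\]
This is $2s$ times the number of eigenvalues in the range. For a single class and the condition $\frac12|E^2-E'^2|\le s$, we get $2s\cdot\frac32N^2$ in the same way. Summing over dyadic ranges and using Weyl's law proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Weyl's law, $\mathcal N(t+s)-\mathcal N(t)$ has mean $s$. By Theorem~\ref{main}, its mean square is
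\[
\lim_{K\to\infty}\frac1K\sum_{m,n\le K}\max\big(0,\,s-|E_m^2-E_n^2|\big)=s+\int_{-s}^s(s-|v|)\,dv=s+s^2 .
\]
Hence its variance is $s$. The statement on simple eigenvalues follows by letting $s\to0$ in Theorem~\ref{main}.
\end{proof}

\end{document}
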